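\documentclass{amsart}
\usepackage{amsmath,amscd,amsfonts,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[The real section conjecture for \'etale homotopy types]{On the real section conjecture for \'etale homotopy types of schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove the real section conjecture in \'etale homotopy theory for every quasi-compact and quasi-separated scheme over a real closed field, with no condition on its fundamental group. We deduce it from an Artin--Schreier theorem for the \'etale homotopy types of schemes. We also show that the analogous conjecture for the actions of a finite group on varieties, in all characteristics, holds exactly when the order of the group is a prime power.
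\end{abstract}
\maketitle

\section{Introduction}

All schemes in this paper are quasi-compact and quasi-separated. For a scheme $X$ let $\Pi(X)$ denote its profinite \'etale homotopy type, and for profinite spaces $B$ and $Z$ let $[B,Z]$ denote the set of homotopy classes of maps $B\rightarrow Z$. When $X$ is a scheme over a field $k$, let $S(X/k)$ be the set of homotopy classes of sections of $\Pi(X)\rightarrow\Pi(\Spec k)$. If $X$ is a geometrically connected \'etale $K(\pi,1)$, for example a hyperbolic curve, then $S(X/k)$ is the set of conjugacy classes of splittings of
\begin{equation}
\CD
1@>>>\pi_1(X_{\overline k})@>>>\pi_1(X)@>>>\Gal(\overline k/k)@>>>1.
\endCD
\end{equation}

Let $X_r$ be the real spectrum of $X$. A point $\xi\in X_r$ consists of a point of $X$ and an ordering of its residue field. Write $k(\xi)$ for the real closure of this ordered field. The morphism $\Spec k(\xi)\rightarrow X$ induces a map
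$$a_X(\xi):B\mathbb Z/2\simeq\Pi(\Spec k(\xi))\longrightarrow\Pi(X).$$
Suppose that $X$ is a scheme over a real closed field $R$. Then $\Pi(\Spec k(\xi))\rightarrow\Pi(\Spec R)$ is an equivalence, so $a_X(\xi)$ defines an element $s_X(\xi)\in S(X/R)$. Our first result is the following
\begin{thm} For every scheme $X$ over a real closed field $R$ the map $s_X$ is constant on the connected components of $X_r$, and
$$s_X:\pi_0(X_r)\longrightarrow S(X/R)$$
is a bijection. In particular $\pi_0(X(\mathbb R))\rightarrow S(X/\mathbb R)$ is a bijection for every scheme $X$ of finite type over $\mathbb R$.
\end{thm}
The last assertion is the real section conjecture in \'etale homotopy theory, as formulated by Holzschuh \cite{Ho} following Quick \cite{Qu}. For curves of positive genus it is a theorem of Mochizuki \cite{Mo}. P\'al \cite{Pa1} reproved this using Smith theory and treated certain aspherical varieties of higher dimension, and Wickelgren \cite{Wi} gave a pro-$2$ and a $2$-nilpotent refinement. The injectivity for projective varieties was studied in \cite{Pa3}.

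The closest earlier work is \cite{Ho}. There the pro-$2$ variant of the conjecture is derived from the Sullivan conjecture when $X(\mathbb C)$ is a finite dimensional equivariant CW-complex. The conjecture itself is proved there when, in addition, $\Pi(X_{\mathbb C})$ is nilpotent. Theorem 1.1 removes both hypotheses. For schemes of finite type over $\mathbb R$ we also compute the mod $2$ cohomology of the whole profinite space of sections (Theorem 4.3).

We derive Theorem 1.1 from a statement which involves no base field. Every component of $X$ gives a class of constant maps into $\Pi(X)$, and we have the following
\begin{thm} Let $X$ be a scheme and let $p$ be a prime.
\begin{enumerate}
\item[$(i)$] If $p$ is odd, then $\pi_0(X)\rightarrow[B\mathbb Z/p,\Pi(X)]$ is a bijection.
\item[$(ii)$] The map $a_X$ is constant on the connected components of $X_r$. Together with the constant maps it furnishes a bijection
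$$\pi_0(X)\sqcup\pi_0(X_r)\longrightarrow[B\mathbb Z/2,\Pi(X)].$$
\end{enumerate}
\end{thm}
For the spectrum of a field this is the theorem of Artin and Schreier: the absolute Galois group has no odd torsion, and its conjugacy classes of involutions correspond to the orderings of the field. The cohomological counterpart of Theorem 1.2, that the real spectrum governs \'etale cohomology in high degrees, is due to Cox \cite{Co} and Scheiderer \cite{Sc}.

Our main tool is Theorem 3.4. It says that the mod $p$ cohomology of the homotopy fixed points of a finite $p$-group, acting on an arbitrary profinite space, is unchanged by equivariant maps which are isomorphisms on mod $p$ cohomology. It also applies to algebraic group actions. Let a finite group $G$ act on a quasi-projective scheme $X$ over an algebraically closed field $k$, and let $S(X,G)$ be the set of components of the homotopy fixed point space $\Pi(X)^{hG}$. The inclusion of the fixed locus induces a map
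$$s_{X,G}:\pi_0(X^G)\longrightarrow S(X,G).$$
\begin{thm} If the order of $G$ is a power of a prime $p$, then $s_{X,G}$ is a bijection for every $X$ and $k$ as above, even when $k$ has characteristic $p$. If the order of $G$ is not a prime power, then there is a smooth complex variety $X$ with an action of $G$ such that $X^G$ is empty and $S(X,G)$ is not.
\end{thm}
Over $\mathbb C$ the first claim was proved for curves, abelian varieties and certain other aspherical varieties in \cite{Pa1} and \cite{Pa2}, where arbitrary finite groups are allowed in the case of curves. Results on the components of homotopy fixed points of finite dimensional complexes, without profinite completion, can be found in \cite{Ca} and \cite{DZ}. In positive characteristic Theorem 1.3 has a consequence for fundamental groups in all dimensions. Let $\pi_1(X,G)$ denote the \'etale fundamental group of the quotient stack $[X/G]$.
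\begin{cor} Let $X$ be a connected affine variety over an algebraically closed field of positive characteristic, and let $G$ be a group of prime power order acting on $X$. Then $\pi_0(X^G)$ is in natural bijection with the set of $\pi_1(X)$-conjugacy classes of splittings of
$$\CD1@>>>\pi_1(X)@>>>\pi_1(X,G)@>>>G@>>>1.\endCD$$
\end{cor}
\begin{cont} In the second section we extend Lannes's computation of the cohomology of mapping spaces to all profinite spaces, by counting fixed points in the fibres of a Sylow covering. We apply this to homotopy fixed points in the third section, and to real varieties in the fourth. Theorems 1.1 and 1.2 are proved in the fifth section. The last section deals with finite group actions.
\end{cont}

\section{Lannes's functor and profinite spaces}

\begin{notn} We work in the $\infty$-category of spaces. A space is \emph{$\pi$-finite} if it has finitely many components, and each of these has only finitely many non-trivial homotopy groups, all of them finite. It is \emph{$p$-finite} if these are moreover $p$-groups. A profinite space is a pro-object $Z=\varprojlim Z_{\alpha}$ in $\pi$-finite spaces, and $\widehat K$ denotes the profinite completion of a space $K$. For the basic properties of these notions see Appendix E of \cite{Lu} and section 2 of \cite{Ho}.

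Fix a prime $p$ and put $V=\mathbb Z/p$. Unless we say otherwise, cohomology has coefficients in $\mathbb F_p$. By definition
$$H^*(Z)=\varinjlim H^*(Z_{\alpha}),\quad\pi_0(Z)=\varprojlim\pi_0(Z_{\alpha}),\quad
\Map(BV,Z)=\varprojlim\Map(BV,Z_{\alpha}).$$
The last object is a profinite space whose set of components is $[BV,Z]$. Let $c:Z\rightarrow\Map(BV,Z)$ be the inclusion of the constant maps. Evaluation at the base point is a retraction for $c$.

A map of profinite spaces is a \emph{$p$-equivalence} if it induces an isomorphism on $H^n$ for every $n$. It is a \emph{$p$-equivalence in high degrees} if it does so for all sufficiently large $n$. Since $H^0(Z)$ is the ring of locally constant functions on the profinite set $\pi_0(Z)$, a $p$-equivalence induces a bijection on $\pi_0$. We call a graded vector space \emph{bounded} if it vanishes in all sufficiently large degrees.
\end{notn}
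\begin{notn} Let $T$ be Lannes's functor, the left adjoint of $M\mapsto H^*(BV)\otimes M$ on the category of unstable modules over the Steenrod algebra. The decomposition $H^*(BV)=\mathbb F_p\oplus\widetilde H^*(BV)$ gives a natural splitting $TM=M\oplus\overline TM$. For every profinite space $Z$ the evaluation map $BV\times\Map(BV,Z)\rightarrow Z$ induces by adjunction a natural map
$$\lambda_Z:TH^*(Z)\longrightarrow H^*(\Map(BV,Z)).$$
The composition $c^*\circ\lambda_Z$ is the projection onto $H^*(Z)$. We will use the following theorems (see \cite{La} and \cite{Sw}, and for the last one also \cite{DS} and \cite{Mor}).
\begin{enumerate}
\item[(T1)] The functors $T$ and $\overline T$ are exact and commute with colimits.
\item[(T2)] We have $\overline TM=0$ for every bounded unstable module $M$.
\item[(T3)] The map $\lambda_Z$ is an isomorphism for every $p$-finite space $Z$.
\end{enumerate}
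\end{notn}
\begin{lemma} Let $q:Y\rightarrow Z$ be a covering of spaces such that every fibre is finite, of cardinality prime to $p$. Let $q_1,q_2:Y\times_ZY\rightarrow Y$ be the projections. Then the sequence
$$\CD0@>>>H^*(Z)@>{q^*}>>H^*(Y)@>{q_1^*-q_2^*}>>H^*(Y\times_ZY)\endCD$$
is exact.
\end{lemma}
\begin{proof} We can assume that $Z$ is connected. Let $d$ be the degree of $q$. The transfer satisfies $q_*q^*=d$, so $q^*$ is injective. If $q_1^*a=q_2^*a$, then the compatibility of the transfer with base change gives
$$da=q_{1*}q_1^*a=q_{1*}q_2^*a=q^*q_*a.$$
As $d$ is invertible in $\mathbb F_p$, the class $a$ lies in the image of $q^*$.
\end{proof}
\begin{lemma} Let $Z$ be a $\pi$-finite space such that the fundamental group of each component is a $p$-group. Then $\lambda_Z$ is an isomorphism.
\end{lemma}
\begin{proof} The source and the target of $\lambda_Z$ both turn finite disjoint unions into direct sums, so we can assume that $Z$ is connected. Let $P$ be its fundamental group and $\widetilde Z$ its universal cover. Localisation at $p$ is functorial, so $\widetilde Z\rightarrow\widetilde Z_{(p)}$ is $P$-equivariant. Taking homotopy orbits we obtain a map
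$$f:Z\longrightarrow Z'=(\widetilde Z_{(p)})_{hP}$$
to a $p$-finite space. Its fibre $F$ is simply connected, and for $n\geq2$ the group $\pi_n(F)$ is the prime to $p$ part of $\pi_n(Z)$. A simply connected space whose homotopy groups are finite of order prime to $p$ has the mod $p$ cohomology of a point. Hence $f$ is a $p$-equivalence by the Serre spectral sequence.

The fibre of $\Map(BV,Z)\rightarrow\Map(BV,Z')$ over any point is the space of sections of a fibration over $BV$ with fibre $F$. We have $H^i(V,\pi_n(F))=0$ for all $i>0$ and for every action of $V$. Obstruction theory along the finite Postnikov tower of $F$ therefore shows that this space of sections is non-empty and connected, and that its $n$-th homotopy group is $\pi_n(F)^V$. So it also has the mod $p$ cohomology of a point, and $\Map(BV,f)$ is a $p$-equivalence. The lemma follows from (T3), applied to $Z'$, and the naturality of $\lambda$.
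\end{proof}
\begin{prop} The map $\lambda_Z$ is an isomorphism for every profinite space $Z$.
\end{prop}
\begin{proof} Both sides turn cofiltered limits into colimits, and finite disjoint unions into direct sums. Hence we can assume that $Z$ is $\pi$-finite and connected. Let $q:Y\rightarrow Z$ be the covering which corresponds to a Sylow $p$-subgroup of $\pi_1(Z)$. Its degree $d$ is prime to $p$. Put $Y_2=Y\times_ZY$. This is a finite covering of $Y$, so Lemma 2.4 applies to both $Y$ and $Y_2$.

The fibre of $\Map(BV,Y)\rightarrow\Map(BV,Z)$ over a map $\phi$ is the space of sections of the covering $\phi^*Y\rightarrow BV$. This is the set of fixed points of $V$ acting on a set with $d$ elements, so its cardinality is congruent to $d$ modulo $p$. Thus $\Map(BV,q)$ also satisfies the hypothesis of Lemma 2.3. Since $\Map(BV,-)$ preserves fibre products, Lemma 2.3 and (T1) give a commutative diagram with exact rows:
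$$\minCDarrowwidth16pt\CD
0@>>>TH^*(Z)@>>>TH^*(Y)@>>>TH^*(Y_2)\\
@.@VV{\lambda_Z}V@VV{\lambda_Y}V@VV{\lambda_{Y_2}}V\\
0@>>>H^*(\Map(BV,Z))@>>>H^*(\Map(BV,Y))@>>>H^*(\Map(BV,Y_2)).
\endCD$$
The two vertical maps on the right are isomorphisms, and hence so is $\lambda_Z$.
\end{proof}
\begin{rem} For the classifying space of a finite group Proposition 2.5 is a theorem of Lannes. See \cite{Bo} for profinite groups, and \cite{DZ} for related comparisons of mapping spaces. Lemma 2.3 is a form of the stable element method of Cartan and Eilenberg. Counting the fixed points in a fibre of a covering modulo $p$ is the device used for curves in the proof of Proposition 5.1 of \cite{Pa2}.
\end{rem}
For a profinite space $Z$ let $K(Z)$ be the kernel of $c^*:H^*(\Map(BV,Z))\rightarrow H^*(Z)$.
\begin{cor} Let $f:W\rightarrow Z$ be a map of profinite spaces.
\begin{enumerate}
\item[$(i)$] If $f$ is a $p$-equivalence, then so is $\Map(BV,f)$.
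\item[$(ii)$] If $f$ is a $p$-equivalence in high degrees, then $K(Z)\rightarrow K(W)$ is an isomorphism.
\item[$(iii)$] If $H^*(W)$ is bounded, then $c:W\rightarrow\Map(BV,W)$ is a $p$-equivalence.
\end{enumerate}
\end{cor}
\begin{proof} The first claim is immediate from Proposition 2.5. The same proposition identifies $K(Z)$ naturally with $\overline TH^*(Z)$. In $(ii)$ the kernel and the cokernel of $f^*$ are bounded unstable modules, so $\overline Tf^*$ is an isomorphism by (T1) and (T2). In $(iii)$ the map $c^*$ is surjective, and its kernel vanishes by (T2).
\end{proof}
Part $(iii)$ is a profinite form of Miller's theorem \cite{Mi}.

\section{Homotopy fixed points of $p$-groups}

\begin{notn} Let $G$ be a finite group. The homotopy orbit functor $Z\mapsto Z_{hG}$ is an equivalence between profinite spaces with a $G$-action and profinite spaces over $BG$ (see Theorem E.6.5.1 of \cite{Lu}). In particular every profinite $G$-space $Z$ is a cofiltered limit of $\pi$-finite $G$-spaces $Z_{\alpha}$. Its homotopy fixed points form the profinite space $Z^{hG}=\varprojlim Z_{\alpha}^{hG}$, which is also the space of sections of $Z_{hG}\rightarrow BG$.

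For a normal subgroup $N$ we have $Z^{hG}=(Z^{hN})^{h(G/N)}$. The cohomology of $Z_{hG}$ is the hypercohomology of $G$ with coefficients in the cochains of $Z$, so there is a natural spectral sequence
\begin{equation}
H^i(G,H^j(Z))\Longrightarrow H^{i+j}(Z_{hG}).
\end{equation}
Now let $G=V$. Composition with $Z_{hV}\rightarrow BV$ gives a locally constant map from $\Map(BV,Z_{hV})$ to the finite set $[BV,BV]=\End(V)$. Let $M_{\phi}(Z)$ denote the part lying over $\phi\in\End(V)$.
\end{notn}
\begin{lemma} There is a natural equivalence $BV\times Z^{hV}\simeq M_{\mathrm{id}}(Z)$.
\end{lemma}
\begin{proof} It suffices to construct it naturally for $\pi$-finite $Z$. Consider $BV$ as an abelian topological group, and let $t_b$ be the translation by $b\in BV$. The map $b\mapsto t_b$ is an equivalence from $BV$ onto the component of the identity in $\Map(BV,BV)$. The map
$$BV\times Z^{hV}\longrightarrow M_{\mathrm{id}}(Z),\quad(b,s)\mapsto s\circ t_b$$
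lies over this equivalence. On the fibres over the base point it is the identity of $Z^{hV}$. Therefore it is an equivalence.
\end{proof}
\begin{prop} Let $f:W\rightarrow Z$ be a map of profinite $V$-spaces such that $f_{hV}$ is a $p$-equivalence in high degrees. Then $f^{hV}:W^{hV}\rightarrow Z^{hV}$ is a $p$-equivalence.
\end{prop}
\begin{proof} The constant maps lie in $M_0(Z)$, so there is a natural decomposition
$$K(Z_{hV})=\ker\big(c^*:H^*(M_0(Z))\rightarrow H^*(Z_{hV})\big)\oplus\bigoplus_{\phi\neq0}H^*(M_{\phi}(Z)),$$
and similarly for $W$. By part $(ii)$ of Corollary 2.7 the map $K(Z_{hV})\rightarrow K(W_{hV})$ is an isomorphism. Hence it is an isomorphism on the summand indexed by the identity. By Lemma 3.2 and the K\"unneth formula the map on this summand is the tensor product of $(f^{hV})^*$ with the identity of $H^*(BV)$. So $(f^{hV})^*$ is an isomorphism.
\end{proof}
\begin{thm} Let $G$ be a finite $p$-group and let $f:W\rightarrow Z$ be a map of profinite $G$-spaces. If $f$ is a $p$-equivalence, then so is $f^{hG}:W^{hG}\rightarrow Z^{hG}$.
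\end{thm}
\begin{proof} We argue by induction on the order of $G$, the case of the trivial group being obvious. Choose a normal subgroup $V\leq G$ of order $p$. By (3.1.1) the map $f_{hV}$ is a $p$-equivalence, and hence so is $f^{hV}$ by Proposition 3.3. The latter map is $G/V$-equivariant, and the induction hypothesis applies to it.
\end{proof}
\begin{cor} Let $f:W\rightarrow Z$ be a map of profinite $V$-spaces. Assume that $V$ acts trivially on $W$, that $H^*(W)$ is bounded, and that $f_{hV}$ is a $p$-equivalence in high degrees. Then the induced map $W\rightarrow Z^{hV}$ is a $p$-equivalence.
\end{cor}
\begin{proof} This map is the composition of $c:W\rightarrow\Map(BV,W)=W^{hV}$ and $f^{hV}$. Apply part $(iii)$ of Corollary 2.7 and Proposition 3.3.
\end{proof}

\section{The section conjecture for real varieties}

\begin{notn} We recall the properties of $\Pi$ which we need (see \cite{AM}, \cite{Co} and section 3 of \cite{Ho}).
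\begin{enumerate}
\item[(E1)] We have $\pi_0(\Pi(X))=\pi_0(X)$ and $H^*(\Pi(X))=H^*_{\text{\'et}}(X,\mathbb F_p)$. If a finite group $G$ acts on $X$, then $H^*(\Pi(X)_{hG})$ is the $G$-equivariant \'etale cohomology of $X$.
\item[(E2)] Let $R$ be real closed, with algebraic closure $C$ and Galois group $G$. For a scheme $X$ over $R$ the map $\Pi(X)\rightarrow\Pi(\Spec R)$ is $\Pi(X_C)_{hG}\rightarrow BG$. Consequently $S(X/R)=\pi_0(\Pi(X_C)^{hG})$.
\item[(E3)] For $X$ of finite type over $\mathbb C$ there is a natural equivalence $\widehat{X(\mathbb C)}\simeq\Pi(X)$. It is compatible with complex conjugation when $X$ is defined over $\mathbb R$.
\end{enumerate}
In the rest of this section $p=2$, and we identify $V$ with $\Gal(\mathbb C/\mathbb R)$.
\end{notn}
\begin{lemma} Let $X$ be of finite type over $\mathbb R$. Then $H^*(X(\mathbb R))$ is bounded, and
$$\widehat{X(\mathbb R)}\times BV=\widehat{X(\mathbb R)}_{hV}\longrightarrow\Pi(X_{\mathbb C})_{hV}=\Pi(X)$$
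is a $2$-equivalence in high degrees.
\end{lemma}
\begin{proof} By (E3) we have to show that $H^*(X(\mathbb R))$ and the relative Borel cohomology $H^*_V(X(\mathbb C),X(\mathbb R))$ are bounded. Suppose first that $X$ is affine. By equivariant semi-algebraic triangulation $X(\mathbb C)$ is a finite dimensional $V$-CW-complex (see \cite{Ho}), and $X(\mathbb R)$ is its fixed subcomplex. The group $V$ permutes the remaining cells freely, so
$$H^*_V(X(\mathbb C),X(\mathbb R))=H^*(X(\mathbb C)/V,X(\mathbb R)).$$
Both graded groups are therefore bounded.

By the Mayer--Vietoris sequences the claim holds for a union of two open subschemes if it holds for each of them and for their intersection. Induction on the number of members of an affine open cover proves it for separated $X$, where intersections of affine opens are affine. A second induction proves it in general, since the intersection of an affine open with any open subscheme is separated.
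\end{proof}
\begin{thm} For every scheme $X$ of finite type over $\mathbb R$ the natural map
$$\widehat{X(\mathbb R)}\longrightarrow\Pi(X_{\mathbb C})^{hV}$$
is a $2$-equivalence. In particular $\pi_0(X(\mathbb R))\rightarrow S(X/\mathbb R)$ is a bijection.
\end{thm}
\begin{proof} The first claim follows from Lemma 4.2 and Corollary 3.5. For the second take $\pi_0$ and use (E2). Naturality with respect to a point $x:\Spec\mathbb R\rightarrow X$ shows that the component of $x$ is sent to the section induced by $x$.
\end{proof}

\section{The Artin--Schreier theorem for schemes}

In this section the prime $p$ is arbitrary again.
\begin{lemma} Let $X$ be of finite type over $\mathbb Z$. Then $\Pi(X_{\mathbb R})\rightarrow\Pi(X)$ is a $p$-equivalence in high degrees.
\end{lemma}
\begin{proof} This is well known (compare \cite{Sc}), but we include the argument. Let $f:X\rightarrow\Spec\mathbb Z$ be the structure map, let $d$ be the dimension of $X$, and put $L=Rf_*\mathbb F_p$.

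We first show that $L$ is bounded. Its stalks are the cohomology complexes of the base changes of $X$ to $\overline{\mathbb Q}$ and to the strict henselisations of $\mathbb Z$ at the primes. These are noetherian schemes of dimension at most $d+1$. Their residue fields have transcendence degree at most $d$ over a field of cohomological dimension at most one, so they have cohomological dimension at most $d+1$. The $p$-cohomological dimension of a noetherian scheme is at most the sum of its Krull dimension and the supremum of the $p$-cohomological dimensions of its residue fields (Corollary 3.29 of \cite{CM}). Hence $L$ is concentrated in degrees at most $2d+2$.

For a constructible sheaf $\mathcal F$ on $\Spec\mathbb Z$ the restriction map
$$H^n(\Spec\mathbb Z,\mathcal F)\longrightarrow H^n(\Spec\mathbb R,\mathcal F)$$
is an isomorphism for $n\geq4$, by Artin--Verdier duality (Proposition II.2.3 and Theorem II.3.1 of \cite{Mil2}). Passing to colimits we get the same for all torsion sheaves. By induction on the number of non-zero cohomology sheaves, $H^n(\Spec\mathbb Z,L)\rightarrow H^n(\Spec\mathbb R,L)$ is an isomorphism for all large $n$. The source is $H^n_{\text{\'et}}(X,\mathbb F_p)$. The target is $H^n_{\text{\'et}}(X_{\mathbb R},\mathbb F_p)$, because $X_{\overline{\mathbb Q}}$ and $X_{\mathbb C}$ have the same cohomology.
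\end{proof}
\begin{prop} Let $X$ be of finite type over $\mathbb Z$. If $p$ is odd, then $\pi_0(X)\rightarrow[BV,\Pi(X)]$ is a bijection. If $p=2$, then the constant maps and the real points give a natural bijection
$$\pi_0(X)\sqcup\pi_0(X(\mathbb R))\longrightarrow[BV,\Pi(X)].$$
\end{prop}
\begin{proof} For odd $p$ the cohomology of $X_{\mathbb R}$ injects into that of $X_{\mathbb C}$, so it is bounded. By Lemma 5.1 so is $H^*(\Pi(X))$, and the claim follows from part $(iii)$ of Corollary 2.7.

Let $p=2$ and $W=\widehat{X(\mathbb R)}$. By Lemmas 4.2 and 5.1 the map $W\times BV\rightarrow\Pi(X)$ is a $2$-equivalence in high degrees. Part $(ii)$ of Corollary 2.7 gives an isomorphism
\begin{equation}
K^0(\Pi(X))\longrightarrow K^0(W\times BV)
\end{equation}
between the parts of degree zero. Since $H^*(W)$ is bounded, part $(iii)$ of the same corollary shows that
$$[BV,W\times BV]=\pi_0(X(\mathbb R))\times\{0,\mathrm{id}\},$$
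where the constant maps are the pairs with second coordinate $0$. So the target of (5.2.1) is the space of all functions on the finite set $\pi_0(X(\mathbb R))$.

Let $A$ be the profinite set $[BV,\Pi(X)]$. As $c$ has a retraction, it identifies $\pi_0(X)$ with a closed subset $A_0\subseteq A$. The source of (5.2.1) consists of the locally constant functions on $A$ which vanish on $A_0$. The map (5.2.1) is the pull-back along the map $a:\pi_0(X(\mathbb R))\rightarrow A$ which sends the component of a real point $x$ to the class of $\Pi(x)$.

Because (5.2.1) is surjective, $a$ is injective and its image is disjoint from $A_0$. Suppose that some point of $A$ lies neither in $A_0$ nor in the image of $a$. Then it has an open and closed neighbourhood disjoint from both sets. The characteristic function of this neighbourhood is a non-zero element of the kernel of (5.2.1), which is a contradiction.
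\end{proof}
\begin{notn} We need two standard facts on the real spectrum (see \cite{BCR} and \cite{Sc}).
\begin{enumerate}
\item[(R1)] If $X$ is of finite type over $\mathbb Z$ or over $\mathbb R$, then $X(\mathbb R)\rightarrow X_r$ induces a bijection on connected components.
\item[(R2)] The space $X_r$ is spectral. If $X=\varprojlim X_i$ is a cofiltered limit with affine transition maps, then $X_r=\varprojlim(X_i)_r$.
\end{enumerate}
For affine schemes (R1) follows from Theorem 2.4.5 and Propositions 5.3.6 and 7.5.1 of \cite{BCR}, and the general case follows by taking a finite affine cover. Every open and closed subset of a cofiltered limit of spectral spaces comes from a finite stage. So in (R2) we also have $\pi_0(X_r)=\varprojlim\pi_0((X_i)_r)$, and similarly $\pi_0(X)=\varprojlim\pi_0(X_i)$.
\end{notn}
\begin{proof}[Proof of Theorem 1.2] By Theorem C.9 of \cite{TT} we can write $X=\varprojlim X_i$, where the $X_i$ are of finite type over $\mathbb Z$ and the transition maps are affine. \'Etale cohomology commutes with such limits, so $\Pi(X)\rightarrow\varprojlim\Pi(X_i)$ is a $p$-equivalence. Part $(i)$ of Corollary 2.7 gives
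$$[BV,\Pi(X)]=\varprojlim[BV,\Pi(X_i)].$$
For odd $p$ the theorem now follows from Proposition 5.2.

For $p=2$ that proposition, together with (R1) and (R2), furnishes a bijection
$$b_X:\pi_0(X)\sqcup\pi_0(X_r)\longrightarrow[BV,\Pi(X)]$$
which is given by the constant maps on $\pi_0(X)$. Every morphism from $X$ to a scheme of finite type over $\mathbb Z$ factors through some $X_i$. Hence $b_X$ is the unique map compatible with all such morphisms, and so it is natural in $X$.

It remains to compute $b_X$ on the component of a point $\xi\in X_r$. For $Y=\Spec k(\xi)$ both $Y$ and $Y_r$ are points, and $[BV,\Pi(Y)]$ consists of the constant map and the identity of $BV$. So $b_Y$ sends the point of $Y_r$ to the identity. By naturality for $Y\rightarrow X$, the map $b_X$ sends the component of $\xi$ to $a_X(\xi)$.
\end{proof}
\begin{proof}[Proof of Theorem 1.1] Let $p=2$ and $Z=\Pi(X_C)$, where $C$ is the algebraic closure of $R$. By (E2) and Lemma 3.2 we have
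$$S(X/R)=\pi_0(Z^{hV})=\pi_0(M_{\mathrm{id}}(Z)).$$
Thus $S(X/R)$ is the set of those classes in $[BV,\Pi(X)]$ whose composition with $\Pi(X)\rightarrow\Pi(\Spec R)=BV$ is the identity. The constant maps do not have this property, while every $a_X(\xi)$ does. The first assertion therefore follows from part $(ii)$ of Theorem 1.2. The second follows from (R1), or directly from Theorem 4.3.
\end{proof}
\begin{rem} Let $\Sigma$ be a set of primes containing $2$. The map from $\Pi(X_C)$ to its $\Sigma$-profinite completion is an equivariant $2$-equivalence. By Theorem 3.4 it induces a bijection on the components of the homotopy fixed points. So Theorem 1.1 also holds for the geometrically pro-$\Sigma$ homotopy type. For $\Sigma=\{2\}$ this proves the pro-$2$ section conjecture of \cite{Ho} over real closed fields for all schemes.
\end{rem}

\section{The section conjecture for finite group actions}

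Let $k$ be an algebraically closed field of any characteristic.
\begin{lemma} Let $V$ act on a quasi-projective scheme $X$ over $k$. Then the natural map $\Pi(X^V)\rightarrow\Pi(X)^{hV}$ is a $p$-equivalence.
\end{lemma}
\begin{proof} On a scheme $Y$ of finite type over $k$ every torsion \'etale sheaf has vanishing cohomology in degrees greater than $2\dim Y$ (Theorem VI.1.1 of \cite{Mil1}). In particular $H^*(\Pi(X^V))$ is bounded. Let $j$ be the inclusion of $X-X^V$ into $X$. By Corollary 3.5, (E1) and the long exact sequence of the pair $(X,X^V)$, it suffices to show that the equivariant cohomology $H^*_V(X,j_!\mathbb F_p)$ is bounded.

The quotient map $q:X\rightarrow X/V$ is finite, and its geometric fibres are the orbits of $V$. Put $\mathcal F=q_*j_!\mathbb F_p$. This is a sheaf of $\mathbb F_p[V]$-modules. Its stalk is zero at the image of a fixed point, and is free of rank one over $\mathbb F_p[V]$ at every other point. So the higher cohomology of $V$ with coefficients in each stalk vanishes. Since $q_*$ is exact, we obtain
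$$H^n_V(X,j_!\mathbb F_p)=H^n_V(X/V,\mathcal F)=H^n(X/V,\mathcal F^V).$$
The last group is zero for $n>2\dim X$.
\end{proof}
\begin{prop} Let a finite $p$-group $G$ act on a quasi-projective scheme $X$ over $k$. Then $\Pi(X^G)\rightarrow\Pi(X)^{hG}$ is a $p$-equivalence.
\end{prop}
\begin{proof} We use induction on the order of $G$. If $G$ is not trivial, choose a normal subgroup $V$ of order $p$ and put $Q=G/V$. The map in question is the composition
$$\Pi\big((X^V)^Q\big)\longrightarrow\Pi(X^V)^{hQ}\longrightarrow\big(\Pi(X)^{hV}\big)^{hQ}.$$
The first arrow is a $p$-equivalence by the induction hypothesis, applied to the action of $Q$ on $X^V$. The second is one by Lemma 6.1 and Theorem 3.4.
\end{proof}
\begin{proof}[Proof of Theorem 1.3] The first claim follows from Proposition 6.2 by taking $\pi_0$.

Assume that the order of $G$ is not a prime power. By a theorem of Edmonds and Lee \cite{EL} the group $G$ acts smoothly and without fixed points on $E=\mathbb R^n$ for some $n\geq1$. By \cite{Il} the space $E$ is an $n$-dimensional $G$-CW-complex. Let $U$ be the quotient of the complex regular representation of $G$ by its invariant line, and put $X=U^n-\{0\}$. Then $X^G$ is empty.

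For every proper subgroup $H<G$ we have $U^H\neq0$, so $X(\mathbb C)^H$ is homotopy equivalent to a sphere of dimension at least $2n-1$. The equivariant cells of $E$ have the form $G/H\times D^m$ with $H\neq G$ and $m\leq n$. Hence we can construct a $G$-equivariant map $E\rightarrow X(\mathbb C)$ cell by cell. As $E$ is contractible, $E^{hG}$ is non-empty. Therefore so is $X(\mathbb C)^{hG}$, and by (E3) so is $\Pi(X)^{hG}$.
\end{proof}
\begin{proof}[Proof of Corollary 1.4] By Theorem 1.1.1 of \cite{Ac} every connected affine scheme of positive characteristic is an \'etale $K(\pi,1)$. So $\Pi(X)=B\pi_1(X)$, and hence $\Pi(X)_{hG}=B\pi_1(X,G)$. Homotopy classes of sections of $B\pi_1(X,G)\rightarrow BG$ are the same as $\pi_1(X)$-conjugacy classes of splittings of $\pi_1(X,G)\rightarrow G$. Now apply Theorem 1.3.
\end{proof}

\end{document}
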